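# The sharp regularity of the Teichmüller metric across the strata

Claude

*Autonomous unpublished manuscript*

**Abstract.** Royden proved that the Teichmüller Finsler metric is $C^1$ off the zero section, and Miyachi proved that its restriction to each stratum is real-analytic. We determine its regularity across the strata. The metric is $C^2$ everywhere off the zero section, and the inverse of the Teichmüller–Beltrami map is $C^1$. Their top derivatives have modulus of continuity $1/\log(1/t)$. This modulus is optimal in every neighbourhood of every non-principal vector, even within one tangent space. We also compute the fibre Hessian at every vector, and show that the metric is strictly plurisubharmonic exactly on the principal stratum.

## 1. Introduction

Let $\mathcal T=\mathcal T_{g,n}$ be the Teichmüller space of compact genus $g$ surfaces $X$ with a set $P$ of $n$ marked points. We assume $k=3g-3+n\ge2$; for $k=1$ the metric is hyperbolic.

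The cotangent space at $X$ is $Q(X)=H^0(X,K_X^2(P))$, with pairing $\langle[\mu],q\rangle=\int_X\mu q$. Let $N(q)=\int_X|q|$, and let $F$ be the dual norm on $T\mathcal T$. This is the Teichmüller metric. Put
$$H=\tfrac12N^2,\qquad L=\tfrac12F^2,\qquad \mathcal B(q)=N(q)\,[\bar q/|q|].$$
The *Teichmüller–Beltrami map* $\mathcal B:T^*\mathcal T\setminus0\to T\mathcal T\setminus0$ is a homeomorphism. We write $\Psi=\mathcal B^{-1}$.

The *singular points* of $q\ne0$ are its zeros and the marked points. We call $q$, and also $\mathcal B(q)$, *principal* if all zeros are simple and every marked point is a pole.

### Previous results

- Royden [Ro] proved that $N$ and $F$ are $C^1$ off the zero section. He also showed that $N$ is in general not twice differentiable, so $\mathcal B$ is not differentiable. See [EK, Ga] for $n>0$.
- Miyachi [Mi, Theorems A and B] proved that $\mathcal B$ maps each stratum real-analytically and diffeomorphically onto its image, and that $F$ is real-analytic on that image. He conjectured that $F$ is (strictly) plurisubharmonic [Mi, Chapter 11]. The non-strict statement follows from [DWZZ, Theorem 6.6].
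- Rees proved that the Teichmüller *distance* is $C^2$ [Re1] but not $C^{2+\varepsilon}$ [Re2]. These statements concern pairs of distinct points. They do not by themselves control second derivatives of $F$, which is a limit on the diagonal.

To my knowledge, $C^1$ was the best differentiability class known for $F$ across the strata.

### New results

Call a map $C^{r,\log}$ if it is $C^r$ and each derivative $f$ of order $r$ locally satisfies
$$|f(y)-f(y')|\le \frac{C}{\log(1/|y-y'|)}.$$

**Theorem 1.** *On all of $T\mathcal T\setminus0$, the metric $F$ is $C^{2,\log}$ and the map $\Psi$ is $C^{1,\log}$, jointly in base point and vector.*

For $q\in Q(X)\setminus0$, let $V_q=\{\psi\in Q(X):\int_X|\psi|^2/|q|<\infty\}$. On $V_q$ define
$$G_q(\psi,\chi)=N(q)\int_X\operatorname{Im}\frac\psi q\,\operatorname{Im}\frac\chi q\,|q|+\Big(\int_X\operatorname{Re}\frac\psi q\,|q|\Big)\Big(\int_X\operatorname{Re}\frac\chi q\,|q|\Big).$$
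This is a real inner product, because a real-valued meromorphic function is constant.

**Theorem 2.** *Let $q\in Q(X)\setminus0$, $v=\mathcal B(q)$ and $\dot v\in T_X\mathcal T$. The fibre Hessian of $L$ is*
$$D^2L(v)(\dot v,\dot v)=\max_{\chi\in V_q}\big(2\operatorname{Re}\langle\dot v,\chi\rangle-G_q(\chi,\chi)\big).$$
*Its kernel and the kernel of $D\Psi(v)$ both equal the annihilator of $V_q$. Its real rank is $2g$ if $q$ is the square of an abelian differential. Otherwise the rank is $2g-2+\nu$, where $\nu$ is the number of zeros and poles of odd order.*

**Theorem 3.** *For $v\in T_X\mathcal T\setminus0$ the following are equivalent.*

1. *$v$ is principal.*
2. *$F$ is real-analytic near $v$ in $T\mathcal T$.*
3. *On some neighbourhood of $v$ in $T_X\mathcal T$, the Hessian of $F|_{T_X\mathcal T}$ has modulus of continuity $o(1/\log(1/t))$.*
4. *$D\Psi(v)$ is invertible.*
5. *The Levi form of $F$ on $T\mathcal T$ is positive definite at $v$.*

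Thus the inverses of Miyachi's stratumwise diffeomorphisms fit together into one $C^1$ map, and the modulus in Theorem 1 cannot be improved. The strict form of his conjecture holds on the principal stratum and fails everywhere else.

As in [Re1], we compute at generic points and then pass to the limit. The main new estimate is Proposition 8. It solves the linearised Legendre equation by a potential on the canonical double cover, and this potential stays bounded however the singular points collide.

## 2. Setting

### Standard facts

Let $\Sigma\to X$ be the canonical double cover, on which $q=\phi^2$. "Odd" means anti-invariant under its involution.

Each stratum is a complex submanifold of $T^*\mathcal T$. The odd periods of $\phi$, relative to the singular points, are holomorphic local coordinates on it [Ve, MS]. On the principal stratum these coordinates are the odd class $[\phi]\in H^1(\Sigma,\mathbb C)$.

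In period coordinates $N=\frac i4\int_\Sigma\phi\wedge\bar\phi$ is a Hermitian form, and the Teichmüller flow $g_t$ is linear. We have $\mathcal B(q)=N(q)\frac d{dt}\big|_{t=0}\pi(g_tq)$, where $\pi$ is the projection to $\mathcal T$. So $N$ and $\mathcal B$ are real-analytic on each stratum. Given this, Theorem 1 recovers [Mi, Theorems A and B]: differentiating $\Psi\circ\mathcal B=\mathrm{id}$ shows that $\mathcal B$ is an immersion on each stratum.

Since $k\ge2$, we have $2g+n\ge4$. Hence $K_X^2(P)$ has degree at least $2g$ and no base points. By Bertini's theorem, principal differentials are dense in every $Q(X)$.

### Local notation

Fix $q_0\in Q(X_0)\setminus0$. Holomorphic coordinates $x$ near $X_0$ give coordinates $u=(x,p)$ on $T^*\mathcal T$ and $(x,v)$ on $T\mathcal T$. Write $q_u$ for the differential with coordinates $u$, and $p\cdot v=\operatorname{Re}\langle v,q_u\rangle$.

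Derivatives in $u$ are real derivatives along vectors $a,b\in\mathbb C^{2k}$. We identify a vertical vector $(0,\dot p)$ with the corresponding $\psi\in Q(X)$. Outside integrals, $|\psi|$ means $|\dot p|$.

At each singular point of $q_0$, choose a holomorphic fibre coordinate $z$ on the universal curve, centred at that point. At a marked point, require $z=0$ on the marked section. After rescaling, the discs $|z|<4$ are embedded and disjoint. Let $D(r)$ be the union of the discs $|z|<r$, and let $D=D(1)$. Trivialise the family smoothly near $X_0$, preserving $z$ on $D(3)$.

Take a small ball $U$ about the coordinates $u_0$ of $q_0$. For $u\in\bar U$, the singular set $Z_u$ then lies in $D(1/4)$. On each disc, $q_u=q(u,z)\,dz^2$ with
$$q(u,z)=e(u,z)\,z^{-\sigma}\prod_{j=1}^m(z-c_j).\tag{1}$$
Here $\sigma=1$ on marked discs and $\sigma=0$ on the others. The functions $e$, $1/e$ and $\partial_ze$ are uniformly bounded on $D(2)$.

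Fix $M$ with $M\ge m+1$ for every disc. Let $\rho=\rho_u(z)$ be the distance from $z$ to the singular points in its disc. On $D$,
$$|q|\ge C^{-1}\rho^M,\qquad|\partial_zq/q|\le C/\rho,\qquad|\partial_u^jq|\le C|z|^{-\sigma}\le C/\rho\quad(j\le3).\tag{2}$$

**Constants $C$ depend only on these choices, and never on the distances between singular points.**

Integrals of functions over $D$ are taken against area in $z$. Put $q_a=\partial_aq(u,z)$ and
$$E_u(a;\Omega)=\int_\Omega\frac{|q_a|^2}{|q|},\qquad B_u(a,b;\theta)=\int_D\theta\,\operatorname{Im}\frac{q_a}q\,\operatorname{Im}\frac{q_b}q\,|q|.$$
We omit $\theta$ when it is $1$. These integrals converge for principal $u$.

**Lemma 4.** *The function $H$ is $C^1$ on $U$, and $DH$ is Hölder continuous. There is a Hölder continuous family of bilinear forms $R_u$, $u\in U$, such that for principal $u$*
$$D^2H(u)=N(u)B_u+R_u.\tag{3}$$
*For principal $u$, the restriction of $D^2H(u)$ to vertical vectors is $G_{q_u}$, and*
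$$|\psi|^2+B_u(\psi,\psi)\le C\,D^2H(u)(\psi,\psi).\tag{4}$$

*Proof.* The contribution of $X\setminus D$ to $N$ is smooth in $u$. On $D\setminus Z_u$,
$$\partial_a|q|=\operatorname{Re}\frac{q_a\bar q}{|q|},\qquad\partial_a\partial_b|q|=\operatorname{Im}\frac{q_a}q\operatorname{Im}\frac{q_b}q\,|q|+\operatorname{Re}\frac{q_{ab}\bar q}{|q|}.$$
By (2) and dominated convergence, we may differentiate once under the integral. Near a principal $u$, the second expression is $O(1/\rho)$ and so is uniformly integrable. There we may differentiate twice.

Let $J(u)=\int_Dq_a\bar q/|q|$ or $\int_Dq_{ab}\bar q/|q|$, for unit vectors $a,b$. Split $D$ at $\rho_u=\delta$, and use $\big|A/|A|-A'/|A'|\big|\le2|A-A'|/|A|$ where $\rho_u\ge\delta$. This gives
$$|J(u)-J(u')|\le C(\delta+|u-u'|\delta^{-M-1}).$$
So $J$ is Hölder continuous. Since $D^2H=N\,D^2N+DN\otimes DN$, the first two assertions follow. The same differentiation within $Q(X)$ gives $G_q$.

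By Cauchy–Schwarz,
$$G_q(\psi,\psi)\ge\Big(\int_X\Big|\operatorname{Im}\frac{\psi\bar q}{|q|}\Big|\Big)^2+\Big(\int_X\operatorname{Re}\frac{\psi\bar q}{|q|}\Big)^2.$$
The right side is continuous in $(u,\psi)$ for $u\in\bar U$, and positive for $\psi\ne0$. It is therefore at least $|\psi|^2/C$. Together with (3), this gives (4). ∎

We have $\mathcal B(u)=(x,\partial_pH(u))$ and $L(x,v)=\max_p(p\cdot v-H(x,p))$. The maximiser is unique and continuous in $(x,v)$. So $L$ is $C^1$, with
$$\partial_vL(\mathcal Bu)=p,\qquad\partial_xL(\mathcal Bu)=-\partial_xH(u).\tag{5}$$
By (4) and the inverse function theorem, $\Psi$ and $L$ are real-analytic near principal vectors.

## 3. Three uniform estimates

The first lemma is a localised form of the inequality behind Frankel's spectral gap theorem [Fr]. We prove it directly, by the classical method of averaging over rays.

**Lemma 5.** *Let $u$ be principal and $f=q_a/q$. Let $\theta$ be a real Lipschitz function with compact support in $D$. Then*
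$$\int_D\theta^2|f|^2|q|\le C\int_D\theta^2(\operatorname{Im}f)^2|q|+C\int_D\rho^2|\nabla\theta|^2|f|^2|q|.$$

*Proof.* Work in one disc. Let $W\ge0$ be locally Lipschitz off $Z_u$ and vanish outside a compact subset of $D$. We first show
$$\int W|q|\le C\int\rho\,|\nabla W|\,|q|.\tag{6}$$

For $z\in D\setminus Z_u$, let $K_z$ be the union of the rays from $z$ that make an angle at least $\pi/(2M)$ with $c-z$ for every $c\in Z_u$. Their directions have measure at least $\pi$. Integrating along them gives
$$W(z)\le\frac1\pi\int_{K_z}\frac{|\nabla W(\zeta)|}{|\zeta-z|}\,dA(\zeta).$$
For $\zeta\in K_z\cap D$ and $c\in Z_u$, the angle condition gives $|z-c|+|\zeta-z|\le C|\zeta-c|$. Hence $|\zeta-z|\le C\rho(\zeta)$. By (1), also $|q(z)|\le C|q(\zeta)|\,|\zeta/z|^\sigma$. Therefore
$$\frac{|q(z)|}{|\zeta-z|}\le C|q(\zeta)|\Big(\frac1{|\zeta-z|}+\frac1{|z|}\Big).$$
The integral of the right side over $|z-\zeta|\le C\rho(\zeta)$ is at most $C\rho(\zeta)|q(\zeta)|$. Fubini's theorem gives (6).

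Take $W=\theta^2|f|^2$. The left side of (6) is finite, so Cauchy–Schwarz gives
$$\int\theta^2|f|^2|q|\le C\int\rho^2\big(\theta^2|\partial_zf|^2+|\nabla\theta|^2|f|^2\big)|q|.\tag{7}$$
The function $y=\operatorname{Im}f$ is harmonic off $Z_u$, and $|\nabla y|=|\partial_zf|$. Apply Caccioppoli's inequality $\int\kappa^2|\nabla y|^2\le4\int y^2|\nabla\kappa|^2$ with $\kappa=\theta(\rho-t)_+|q|^{1/2}$. By (2),
$$|\nabla\kappa|\le C(|\theta|+\rho|\nabla\theta|)|q|^{1/2}.$$
Let $t\to0$ and substitute the result in (7). ∎

**Lemma 6.** *In one disc $\Delta$ of $D$, let $S$ consist of $Z_u\cap\Delta$ and at most one further point of $D(1/2)$. Let $\rho_S$ be the distance to $S$. If $\Phi$ is holomorphic and integrable on $\Delta\setminus S$, and $|\Phi|\le\rho_S^{-2}$, then*
$$\Big|\int_\Delta\Phi\,\frac{\bar q}{|q|}\Big|\le C.$$

*Proof.* A region $\{s\le\rho_S\le t\}$ contributes at most $C\log(t/s)$. We may therefore discard the region $\rho_S\ge1/4$. We may also discard the regions $|c-c'|/4\le\rho_S\le4|c-c'|$, for distinct $c,c'\in S$.

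A bounded number of regions $\{r_1<\rho_S<r_2\}$ remain, with $0\le r_1<r_2\le1/4$. For each of them, every distance between points of $S$ is either at most $r_1/4$ or at least $4r_2$. We may assume $r_2>16r_1$.

The relation $|c-c'|\le r_1/4$ is then an equivalence relation on $S$. Choose one point $c$ in each class. The annuli $A_c=\{2r_1<|z-c|<r_2\}$ are disjoint and lie in the region, and $\frac78|z-c|\le\rho_S\le|z-c|$ on $A_c$. On the rest of the region, $\rho_S\le2r_1$ or $\rho_S\ge r_2/2$. So the rest contributes $O(1)$.

On $A_c$ write $z-c=te^{i\vartheta}$ and $\eta(t)=r_1/t+t/r_2$. The holomorphic functions $(z-c)^2\Phi$ and $(z-c)\partial_zq/q$ are bounded by $C$ there. By Cauchy's estimates, each differs from its constant Laurent coefficient by $O(\eta(t))$.

For the second function that coefficient is the number $\ell$ of enclosed zeros minus enclosed poles. Since $\partial_\vartheta\arg q=\operatorname{Re}((z-c)\partial_zq/q)$, we obtain
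$$\Phi\,\frac{\bar q}{|q|}=t^{-2}\big(\gamma(t)e^{-i(\ell+2)\vartheta}+O(\eta(t))\big)$$
for some function $\gamma$. The disc contains at most one pole, so $\ell\ge-1$ and the main term has mean zero on each circle. The error contributes at most $C\int_{2r_1}^{r_2}\eta(t)\,dt/t\le C$. ∎

**Lemma 7.** *Let $\Sigma$ be a compact connected Riemann surface. Let $\mathcal G$ be real and harmonic off two points $\xi_\pm$, with singularities $\mp\log|z-\xi_\pm|$. On any conformally embedded closed unit disc avoiding $\xi_\pm$, we have $|\nabla\mathcal G(0)|\le16$.*

*Proof.* The flux through each regular level set is $2\pi$. So the Dirichlet integral of $\mathcal G$ over $\{s<\mathcal G<t\}$ is $2\pi(t-s)$.

Let $K=\max(1-|\zeta|)|\nabla\mathcal G(\zeta)|$ be attained at $\zeta_0$, and put $r=(1-|\zeta_0|)/2$. On $|\zeta-\zeta_0|<r$ we have $|\nabla\mathcal G|\le K/r$, so the oscillation of $\mathcal G$ there is at most $2K$. The mean value inequality gives
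$$\pi K^2/4=\pi r^2|\nabla\mathcal G(\zeta_0)|^2\le4\pi K.$$
Thus $K\le16$. ∎

## 4. The derivative of $\Psi$ at principal vectors

For $0<\delta<1/4$, put $\lambda=\log(1/\delta)$. Define the logarithmic cutoff
$$\theta_{u,\delta}=\min\{1,\max\{0,\lambda^{-1}\log(\delta/\rho_u)\}\}.$$
It has compact support in $D(1/2)$ and equals $1$ where $\rho_u\le\delta^2$. Its gradient is supported in $\{\delta^2\le\rho_u\le\delta\}$, and
$$\rho_u|\nabla\theta_{u,\delta}|\le1/\lambda,\qquad\int_D|\nabla\theta_{u,\delta}|^2\le C/\lambda.\tag{8}$$

**Proposition 8.** *Let $u\in U$ be principal. Let $w=(\dot x,\dot v)$ with $|w|\le1$, and put $a=D\Psi(\mathcal Bu)w$.*

*(a) We have $|a|+E_u(a;D)\le C$.*

*(b) For every $b\in\mathbb C^{2k}$ and every real Lipschitz $\theta$ with compact support in $D(1/2)$,*
$$|B_u(a,b;\theta)|\le C\int_D|\nabla\theta|\,|q_b|\,|q|^{-1/2}.$$

*(c) For $0<r<1/16$, we have $E_u(a;\{\rho_u\le r\})\le C/\log(1/r)$.*

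*Proof.* The vector $a=(\dot x,\dot p)$ satisfies
$$D^2H(u)(a,\psi)=\psi\cdot\dot v\qquad\text{for all vertical }\psi.\tag{9}$$

**Forms on the double cover.** The cover $\Sigma$ is connected, being branched over all of $Z_u$. Let $\hat D$ be the preimage of $D$. Use the inner product $(\alpha,\beta)=\frac14\int_\Sigma\alpha\wedge*\bar\beta$, so that $\|\phi\|^2=N(q)$. The map $\psi\mapsto\psi/\phi$ identifies $Q(X)$ with the odd holomorphic forms on $\Sigma$.

Differentiate local branches of $\sqrt{q_u}$ in the smooth trivialisation, and put $\alpha_b=2\partial_b\sqrt{q_u}$. This is an odd closed form. On $\hat D$ it equals $q_b\,dz/\sqrt q$, which is holomorphic even at the branch points. Off $\hat D$ it is pointwise $O(|b|)$. In particular $\|\alpha_b^{0,1}\|\le C|b|$. For vertical vectors, $\alpha_\psi=\psi/\phi$.

**Proof of (a).** For $b=(\dot x,0)$, take the Hodge decomposition
$$\alpha_b=\omega_1+\bar\omega_2+dh_0,$$
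with $\omega_1,\omega_2$ odd and holomorphic. Since $\|\partial h_0\|=\|\bar\partial h_0\|$,
$$\|\alpha_b-\omega_1\|^2\le2\|\alpha_b^{0,1}\|^2\le C.$$
Compactness and the identity theorem give
$$|\psi|\le C\|\psi/\phi\|_{L^2(\Sigma\setminus\hat D)}\qquad(\psi\in Q(X)).\tag{10}$$
Hence $\omega_1=\psi_0/\phi$ with $|\psi_0|\le C$. So $a_0=b-\psi_0$ lifts $\dot x$ and satisfies
$$\alpha_{a_0}=\bar\omega_2+dh_0,\qquad|a_0|+E_u(a_0;D)\le C.\tag{11}$$
(This is the horizontal lift of [Mi, Chapter 12].)

Write $a=a_0+\psi$. By (9), (3) and (11),
$$D^2H(\psi,\psi)=\psi\cdot\dot v-D^2H(a_0,\psi)\le C\big(|\psi|+B_u(\psi,\psi)^{1/2}\big).$$
Now (4) gives $|a|+B_u(a,a)\le C$. Apply Lemma 5 with a fixed cutoff equal to $1$ on $D(1/2)$. Since $|q_a|^2/|q|\le C$ on $D(2)\setminus D(1/2)$, we get $E_u(a;D(2))\le C$. This proves (a). The mean value inequality also gives
$$|q_a|\,|q|^{-1/2}\le C/\rho\quad\text{on }D.\tag{12}$$

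**A potential.** Put $f=q_a/q$. By (9), (3) and (a), $|B_u(a,\psi)|\le C|\psi|$ for vertical $\psi$. By (10) and the Riesz representation theorem, there is an odd $(1,0)$-form $\beta$, vanishing on $\hat D$, such that
$$\|\beta\|\le C,\qquad B_u(a,\psi)=\operatorname{Re}(\psi/\phi,\beta).$$
Directly from the definition of $B_u$,
$$B_u(a,b;\theta)=\operatorname{Re}\big(\theta\alpha_b,\ \mathbf 1_{\hat D}\,i(\operatorname{Im}f)\phi\big).\tag{13}$$
Consider the odd $L^2$ form of type $(1,0)$
$$\tau=\mathbf 1_{\hat D}\,i(\operatorname{Im}f)\phi-\beta=\tfrac12\mathbf 1_{\hat D}\,\alpha_a-\tfrac12\mathbf 1_{\hat D}\,\bar f\phi-\beta.$$
Testing with $\psi$ and $i\psi$ shows that $\tau$ is orthogonal to all odd holomorphic forms. It is orthogonal to the even ones by parity. By the Hodge decomposition, $\tau=\partial h$ for an odd function $h\in W^{1,2}(\Sigma)$. By elliptic regularity, $h$ is smooth over $D\setminus Z_u$.

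**The potential is bounded.** We claim that
$$|h|\le C\quad\text{over }D(1/2)\setminus Z_u.\tag{14}$$
Let $\xi_\pm$ be the two points over $z_1\in D(1/2)\setminus Z_u$. Take $\mathcal G$ as in Lemma 7, normalised to be odd. Green's formula gives
$$\int_\Sigma dh\wedge*d\mathcal G=2\pi\big(h(\xi_+)-h(\xi_-)\big),\qquad\int_\Sigma dh\wedge d\mathcal G=0.$$
Since $*d\mathcal G+i\,d\mathcal G=2i\,\bar\partial\mathcal G$ and $h$ is odd,
$$2\pi|h(\xi_+)|=\Big|\int_\Sigma\tau\wedge d\mathcal G\Big|.$$
Put $S=Z_u\cup\{z_1\}$. By Lemma 7, $|d\mathcal G|\le C$ off $\hat D$, and $|\partial_z\mathcal G|\le C/\rho_S$ on $\hat D$. We estimate the three terms of $\tau$ separately.

- The form $\alpha_a$ is smooth and closed, so $\int_\Sigma\alpha_a\wedge d\mathcal G=0$. Hence $\int_{\hat D}\alpha_a\wedge d\mathcal G=-\int_{\Sigma\setminus\hat D}\alpha_a\wedge d\mathcal G=O(1)$.
- The conjugate of $\int_{\hat D}\bar f\phi\wedge d\mathcal G$ is $4i\int_D\Phi\,\bar q/|q|$, where $\Phi=(q_a/\sqrt q)\,\partial_z\mathcal G$. Both factors of $\Phi$ are odd, so $\Phi$ is single-valued and holomorphic on $D\setminus S$. It has at most simple poles, and $|\Phi|\le C\rho_S^{-2}$ by (12). Lemma 6 bounds this term.
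- The form $\beta$ vanishes on $\hat D$, so $\int\beta\wedge d\mathcal G=O(1)$.

This proves (14).

**Proof of (b).** Since $\alpha_b$ is holomorphic on $\hat D$, Stokes' theorem gives $(\alpha_b,\partial(\theta h))=0$. By (13),
$$B_u(a,b;\theta)=\operatorname{Re}(\alpha_b,\theta\,\partial h)=-\operatorname{Re}(\alpha_b,h\,\partial\theta).$$
Now use (14).

**Proof of (c).** Let $\theta=\theta_{u,\delta}$ with $\delta^2=r$, and put $I=\int_D\theta^2|f|^2|q|<\infty$. By (b) and (8),
$$B_u(a,a;\theta^2)\le C\lambda^{-1/2}I^{1/2}.$$
Lemma 5, together with (8) and (a), gives $I\le C\lambda^{-1/2}I^{1/2}+C\lambda^{-2}$. Hence $I\le C/\lambda$. ∎

## 5. Proof of Theorem 1

### Comparing two principal points

Let $u,u'\in U$ be principal, with $\varepsilon=|u-u'|$ small. We show that
$$|D^2L(\mathcal Bu)-D^2L(\mathcal Bu')|\le\frac C{\log(1/\varepsilon)}.\tag{15}$$
Take unit vectors $w=(\dot x,\dot v)$ and $w'=(\dot x',\dot v')$. Put
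$$a=D\Psi(\mathcal Bu)w=(\dot x,\dot p),\qquad a'=D\Psi(\mathcal Bu')w'=(\dot x',\dot p').$$
Differentiating (5) and using (9) gives
$$\begin{aligned}D^2L(\mathcal Bu)(w,w')&=\dot p\cdot\dot v'-D^2H(u)(a,(\dot x',0))\\&=\dot p\cdot\dot v'+\dot p'\cdot\dot v-D^2H(u)(a,a').\end{aligned}$$
The same formula holds with primed and unprimed objects exchanged. Subtracting the two formulas, we get
$$\big(D^2L(\mathcal Bu')-D^2L(\mathcal Bu)\big)(w,w')=\big(D^2H(u)-D^2H(u')\big)(a,a').$$
The vectors $a,a'$ are bounded, and $R_u$ is Hölder continuous. By (3), it suffices to estimate
$$N(u)B_u(a,a')-N(u')B_{u'}(a,a').$$
Set $\delta=\varepsilon^{1/(8M+12)}$ and $\theta=\theta_{u,\delta}$. Split both integrals using this same $\theta$ and $1-\theta$.

On $\{\rho_u\ge\delta^2\}$, (2) shows that $|q|\ge\delta^{2M}/C$ along the whole segment $[u,u']$, and that the parameter derivatives of $q$ are $O(\delta^{-2})$. For fixed bounded vectors, the integrands of $NB$ and $E$ therefore change by
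$$O(\varepsilon\delta^{-4M-6})=O(\varepsilon^{1/2})\tag{16}$$
between $u$ and $u'$. This handles the terms with $1-\theta$.

Let $\Omega=\{\delta^2\le\rho_u\le\delta\}$. At an unmarked point of $Z_u$ we have $|z^\sigma q(u',z)|\le C\varepsilon$. By (1), every point of $Z_u$ is therefore within $C\varepsilon^{1/M}\le\delta$ of $Z_{u'}$. So $\Omega\subset\{\rho_{u'}\le2\delta\}$.

Proposition 8(c), applied at $u$ and at $u'$, gives $E_u(a;\Omega)+E_{u'}(a';\Omega)\le C/\lambda$. By (16) we may exchange the base points:
$$E_{u'}(a;\Omega)+E_u(a';\Omega)\le C/\lambda.$$
Now Proposition 8(b) at $u$ and at $u'$, together with (8), gives
$$|B_u(a,a';\theta)|\le C\lambda^{-1/2}E_u(a';\Omega)^{1/2}\le C/\lambda,$$
$$|B_{u'}(a',a;\theta)|\le C\lambda^{-1/2}E_{u'}(a;\Omega)^{1/2}\le C/\lambda.$$
Since $\lambda$ is a fixed multiple of $\log(1/\varepsilon)$, this proves (15).

### Crossing the other strata

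Principal points are dense. By (15), $D^2L$ extends from the principal vectors to a continuous matrix function $\Lambda$ on the open set $\mathcal B(U)$, and $\Lambda\circ\mathcal B$ obeys the bound in (15).

The non-principal vectors form a countable union of smooth images of manifolds of real dimension at most $4k-2$. Their projection to any real hyperplane in $\mathbb R^{4k}$ has measure zero. So almost every line in a given direction $w$ misses them. On segments of such lines in $\mathcal B(U)$,
$$DL(y+w)-DL(y)=\int_0^1\Lambda(y+tw)\,w\,dt.$$
By continuity, this holds on every segment in $\mathcal B(U)$. Thus $L$ is $C^2$ and $D^2L=\Lambda$.

By (5), $\Psi=(x,\partial_vL)$ is $C^1$, and hence locally Lipschitz. Composing (15) with $\Psi$ shows that $L$ is $C^{2,\log}$. So $F=\sqrt{2L}$ is $C^{2,\log}$ and $\Psi$ is $C^{1,\log}$. ∎

## 6. Proof of Theorem 2

Centre the local setting at $q_0=q$, and take principal $q_j\to q$ in $Q(X)$. We may assume $|\dot v|\le1$. By Theorem 1,
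$$\psi_j=D\Psi(\mathcal Bq_j)\dot v\ \longrightarrow\ \psi=D\Psi(v)\dot v.$$
Proposition 8(a) and Fatou's lemma give $\psi\in V_q$.

Let $\chi\in V_q$. By (9), $G_{q_j}(\psi_j,\chi)=\operatorname{Re}\langle\dot v,\chi\rangle$. The second term of $G_{q_j}$ converges by dominated convergence. Split the first term using $\theta=\theta_{u_0,\delta}$. The part with $1-\theta$ converges. For the other part, Proposition 8(b) and (8) give
$$\limsup_{j\to\infty}|B_{q_j}(\psi_j,\chi;\theta)|\le C\lambda^{-1/2}\Big(\int_X|\chi|^2/|q|\Big)^{1/2}.$$
Letting $\delta\to0$, we obtain
$$G_q(\psi,\chi)=\operatorname{Re}\langle\dot v,\chi\rangle\qquad\text{for all }\chi\in V_q.$$
By (5), $D^2L(v)(\dot v,\dot v)=\operatorname{Re}\langle\dot v,\psi\rangle$. Completing the square gives the stated formula. Moreover, $\psi=0$ exactly when $\dot v$ annihilates $V_q$. The kernel of $D\Psi(v)$ is vertical because $\Psi$ covers the identity, so both kernels are as claimed.

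Finally, $\psi\mapsto\psi/\phi$ identifies $V_q$ with the odd holomorphic forms on $\Sigma$. Indeed, a meromorphic form is holomorphic exactly when it is $L^2$. Also, local integrability of $|\psi|^2/|q|$ means $2\operatorname{ord}\psi\ge\operatorname{ord}q-1$, which forces $\psi\in Q(X)$.

If $q$ is a square, $\Sigma$ is two copies of $X$ and $\dim_{\mathbb C}V_q=g$. Otherwise the Riemann–Hurwitz formula gives $\dim_{\mathbb C}V_q=g-1+\nu/2$. ∎

## 7. Proof of Theorem 3

We proved $1\Rightarrow2$ in Section 2, and $2\Rightarrow3$ is clear.

### Conditions 1 and 4 are equivalent

We have $\nu\le4g-4+2n$, with equality exactly for principal $q$. Also $g<k$, since $2g+n\ge4$. By the dimension count above, $V_q=Q(X)$ exactly when $q$ is principal. Now apply Theorem 2.

### Condition 3 implies condition 1

Call $q$ *logarithmic* if it has at least two singular points, one of which has even order. Order $0$ at a marked point counts as even.

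**Lemma 9.** *If $q\in Q(X)$ is logarithmic and $v=\mathcal B(q)$, there are $c>0$, a vector $\dot v$, and vectors $v_t\to v$ in $T_X\mathcal T\setminus\{v\}$ such that*
$$D^2L(v)(\dot v,\dot v)=0,\qquad D^2L(v_t)(\dot v,\dot v)\ge\frac c{\log(1/|v_t-v|)}.$$

*Proof.* If $q$ is not a square, take an odd differential of the third kind $\omega$ on $\Sigma$ whose poles are the two points over a singular point of even order. If $q=\phi^2$ on $X$, take $\omega$ on $X$ with simple poles at two singular points.

Put $\chi=\omega\phi$. At a pole of $\omega$ its order is $\frac12\operatorname{ord}q-1$. This is at least $-1$, and is negative only at a marked point. So $\chi\in Q(X)\setminus V_q$, and $\chi^2/q$ has at most double poles.

Let $q_t=q+t\chi$ for small $t>0$. We claim that
$$\int_X|\chi|^2/|q_t|\le C\log(1/t).\tag{17}$$
The computation is of the type used by Royden [Ro]. Away from the zeros of $q/\chi$, the integrand is at most $C|\chi|$. At a zero of order $j$, choose a coordinate with $q/\chi=z^j$. The bound on the poles of $\chi^2/q$ gives $|\chi|\le C|z|^{j-2}$. After substituting $z=t^{1/j}\zeta$, the local contribution is at most
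$$C\int_{|\zeta|<t^{-1/j}}\frac{|\zeta|^{j-2}}{|\zeta^j+1|}\,dA(\zeta)\le C\log(1/t).$$
This proves (17). By Cauchy–Schwarz, $G_{q_t}(\chi,\chi)\le C\log(1/t)$.

Choose $\dot v$ annihilating $V_q$ with $\langle\dot v,\chi\rangle=1$, and put $v_t=\mathcal B(q_t)$. Theorem 2 gives $D^2L(v)(\dot v,\dot v)=0$. Testing its formula at $q_t$ with real multiples of $\chi$ gives
$$D^2L(v_t)(\dot v,\dot v)\ge1/G_{q_t}(\chi,\chi)\ge c/\log(1/t).$$
Finally, $|v_t-v|\le Ct^\gamma$ for some $\gamma>0$, by Lemma 4. ∎

**Lemma 10.** *Every non-principal $q\in Q(X)\setminus0$ is a limit of logarithmic differentials in $Q(X)$.*

*Proof.* The orders of a quadratic differential sum to $4g-4\ne2$, and $(g,n)\ne(1,1)$. So a differential with a singular point of order $0$ or $2$ has another singular point, and is logarithmic. We may therefore assume that $q$, as a section of $K_X^2(P)$, has a multiple zero $c$.

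Suppose $2g+n\ge5$. Then $K_X^2(P)$ has degree at least $2g+1$ and is very ample. Choose sections $\chi_0,\chi_1$ with $\chi_0(c)\ne0$ such that $z=\chi_1/\chi_0$ is a coordinate centred at $c$. Write $q=y(z)\chi_0$. For small $s\ne0$ we have $y''(s)\ne0$. Hence
$$q-y(s)\chi_0-y'(s)(\chi_1-s\chi_0)$$
has a zero of order exactly $2$ at the unmarked point $z=s$. It tends to $q$ as $s\to0$.

Two cases remain.

- If $(g,n)=(1,2)$, then $2c$ is linearly equivalent to $P$. Distinct points of a torus are inequivalent, so $c$ is unmarked. Thus $q$ has a zero of order $2$.
- If $(g,n)=(2,0)$, then $q$ is a product of two abelian differentials, whose divisors are disjoint or equal. If they are disjoint, $c$ has order $2$. If they are equal, $q$ is a square, and hence a limit of squares with two double zeros. ∎

By Lemmas 9 and 10, the fibre Hessian of $L$ does not have modulus $o(1/\log(1/t))$ on any neighbourhood in $T_X\mathcal T$ of a non-principal vector. The same is true of $F$, because $D^2L=F\,D^2F+DF\otimes DF$ and $F$, $DF$ are locally Lipschitz. This proves $3\Rightarrow1$.

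### Conditions 1 and 5 are equivalent

Write $\mathcal L$ for the Levi form. We have
$$F\,\mathcal L(F)=F^2\big(\mathcal L(\log F)+|\partial\log F|^2\big),\qquad\mathcal L(L)=F\,\mathcal L(F)+|\partial F|^2.\tag{18}$$

Suppose $v$ is not principal. By Theorem 2, the fibre Hessian of $L$ vanishes on a nonzero complex subspace. There $\mathcal L(L)=0$, so $\mathcal L(F)$ is not positive definite.

Now let $v=\mathcal B(u)$ be principal. First consider a direction $w=(\dot x,\dot v)$ with $\dot x\ne0$. Take the lift $a_0$ of (11), and put $q_t=q_{u+ta_0}$ for small complex $t$. The period class of $q_t$ is holomorphic in $t$, with derivative $\frac12[\bar\omega_2]$ at $0$. This derivative is nonzero, because periods are coordinates. At $t=0$,
$$\partial_tN(q_t)=\tfrac i8\int_\Sigma\bar\omega_2\wedge\bar\phi=0,\qquad\partial_t\partial_{\bar t}N(q_t)=-\tfrac14\|\omega_2\|^2<0.$$
The vector $v_t=\mathcal B(u)+tw$ has the same base point as $q_t$. Hence
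$$\log F(v_t)\ge\log|\langle v_t,q_t\rangle|-\log N(q_t),$$
with equality at $t=0$. The first term on the right is harmonic. Therefore $\mathcal L(\log F)(w)>0$, and (18) gives $\mathcal L(F)(w)>0$.

By continuity in $w$, $\mathcal L(\log F)\ge0$ in every direction. Then (18) gives $\mathcal L(L)\le2F\,\mathcal L(F)$. On nonzero vertical vectors $\mathcal L(L)>0$, by Theorem 2. So $\mathcal L(F)$ is positive definite. This completes the proof of Theorem 3. ∎
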